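\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathbb S^2}
\newcommand{\Ht}{\mathbb H^2}
\newcommand{\p}{\partial}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On Schr\"odinger maps of large energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a concentration compactness theorem, without symmetry, for Schr\"odinger maps from the plane to $\Ht$ at every energy, and to $\St$ below the energy of the Townes soliton. If the space-time norms of a sequence of solutions are unbounded, then suitable rescalings converge to a nonconstant eternal solution which is almost periodic modulo symmetries. It follows that solutions which stay small in $BMO$ are global and scatter. For $\St$ the energy threshold in this statement is sharp. We also prove global regularity and scattering for all smooth maps into $\Ht$, of any energy, for which $E-|\mathcal P|^2/\mathcal M$ is below a universal constant, where $\mathcal P$ is the momentum and $\mathcal M$ the mass.
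\end{abstract}
\maketitle

\section{Introduction}

The Dirichlet energy of a map from the plane is scale invariant. For two of the three flows built from it, the behavior of large solutions is understood. Struwe \cite{Str} showed that a singularity of the heat flow produces a harmonic sphere. For wave maps the large data theory is due to Sterbenz and Tataru \cite{ST}, Tao \cite{Tao}, and Krieger and Schlag \cite{KS}. Such theorems have two halves. One shows first that a solution which fails to disperse has a concentrated limit, and then one identifies the limit. For Schr\"odinger maps without symmetry, neither half has to our knowledge been available. In this paper we prove the first half for the targets $\St$ and $\Ht$, and the second in a regime containing data of arbitrarily large energy.

The use of gauges in this problem goes back to Chang, Shatah and Uhlenbeck \cite{CSU} and to Nahmod, Stefanov and Uhlenbeck \cite{NSU}, who asked for a theory at the critical regularity. For small energy this was achieved by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1}, and by Li \cite{Li} for other targets. For large energy there are global results in equivariant classes \cite{BIKT2,BIKT3}, and maps into $\St$ can blow up just above energy $4\pi$ \cite{MRR,Pe}. Without symmetry, Smith \cite{Sm2} treated data with little energy in each dyadic frequency shell. Dodson and Smith \cite{DS} reduced the general problem to a space-time $L^4$ bound; see also \cite{CH1}.

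It is conjectured that all maps into $\Ht$ scatter. A threshold conjecture was made for $\St$ \cite{Ta}, but its scattering part is false. Wei \cite{Wei} and Chung and Han \cite{CH2} recently constructed solitary waves of small amplitude. Their energies tend to $\|\mathsf R\|_2^2<4\pi$, where $\mathsf R$ is the positive radial decaying solution of $\Delta\mathsf R+\mathsf R^3=\mathsf R$.

We show that for $\Ht$, and for $\St$ below $\|\mathsf R\|_2^2$, the only possible obstruction to global regularity and scattering is an eternal solution with precompact orbit. This yields the analogue of the energy dispersion theorem of \cite{ST}, and unconditional scattering for open sets of large data. We do not prove the full conjecture for $\Ht$. What remains of it is a Liouville theorem for these eternal solutions.

The usual route to such a result is a superposition principle for nonlinear profiles. Here it is obstructed twice. Low frequencies rotate the phase of high frequencies by an amount which is not small. Also, profiles with large Galilean parameter do not converge to maps at all. We avoid superposition altogether. We cut time into intervals of unit $L^4$ norm and find one profile in each. We then show that every profile draws its mass from the data at the beginning of the whole time span, so that only boundedly many profiles are distinct. A profile with large Galilean parameter solves the cubic Schr\"odinger equation, apart from the action of the slow waves it runs through. It meets each of these only once, and so Dodson's theorems prevent it from lasting long. Some genuine map must therefore last forever.

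Several tools are borrowed. The caloric gauge is Tao's. Bilinear estimates from conservation laws come from Planchon and Vega \cite{PV}, and were used in related settings in \cite{Sm2,D3,IT}. The minimal energy argument is that of Kenig and Merle \cite{KM}. The cubic equation appears in a similar way in \cite{KSV}, and phase-corrected profiles appear in \cite{KS}.

In Section \ref{s:form} we fix the gauge. In Section \ref{s:main} we state the results and reduce the main theorem to a proposition on profiles. Sections \ref{s:conn} and \ref{s:bil} contain the estimates, and Sections \ref{s:mass}--\ref{s:narrow} prove the proposition. The global results are derived in Section \ref{s:reg}.

\section{Formulation of the problem}\label{s:form}

The target is $\St\subset\R^3$, with $\mu=1$, or $\Ht\subset\R^{2,1}$, with $\mu=-1$. With the corresponding cross product, the equation is
\begin{equation}\label{SM}
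\p_tu=J(u)\nabla_j\p_ju=\p_j(u\times\p_ju),\qquad x\in\R^2 .
\end{equation}
A solution is \emph{smooth} if $u-Q\in C(I;H^k)$ for all $k$ and a fixed point $Q$. Smooth solutions exist locally and continue as long as these norms stay bounded \cite{DW,McG}. Put
$$E(u)=\frac12\int|\nabla u|^2dx,\qquad S_I(u)=\int_I\!\int|\nabla u|^4dx\,dt .$$
Both are invariant under the \emph{rescalings} $u\mapsto\gamma u(t_0+\lambda^2t,x_0+\lambda x)$, where $\gamma$ is an orientation preserving isometry of the target. Let
$$E_*=\infty\ \text{ for }\Ht,\qquad E_*=\|\mathsf R\|_2^2\ \text{ for }\St .$$
\emph{We fix $\bar E<E_*$ and let all constants depend on it.} We use the following theorem of Dodson \cite{D1,D2}. If $\Psi\in C_tL^2_x\cap L^4_{t,x}$ solves
\begin{equation}\label{NLS}
i\p_t\Psi+\Delta\Psi=-\tfrac\mu2|\Psi|^2\Psi
\end{equation}
on an interval and $\|\Psi\|_2^2\le2\bar E$, then $\|\Psi\|_{L^4_{t,x}}\le C(\bar E)$.

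Let $u$ be smooth with $E(u)\le\bar E$. Extend each $u(t)$ by the harmonic map heat flow in a variable $s\ge0$. Take an orthonormal frame $(\mathbf e,J\mathbf e)$ which is parallel in $s$ and constant at $s=\infty$. Let $\psi_\alpha\in\mathbb C$ be the coordinate of $\p_\alpha u$, and let $D_\alpha=\p_\alpha+iA_\alpha$ be the connection, for $\alpha\in\{1,2,t,s\}$. We write $\psi=(\psi_1,\psi_2)$, $A=(A_1,A_2)$ and $w=\psi_t-i\psi_s$. If $s$ is not shown, then $s=0$, except in equations and integrals in $s$. This caloric gauge exists (\cite{Tao,Sm1}; see also \cite{BIKT1,DS}) and satisfies
\begin{gather}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\quad \p_\alpha A_\beta-\p_\beta A_\alpha=-\mu\Im(\bar\psi_\alpha\psi_\beta),\quad A_s=0,\quad\psi_s=D_j\psi_j,\label{str}\\
A_\alpha(s)=\mu\int_s^\infty\Im(\bar\psi_s\psi_\alpha)\,ds',\label{Aint}\\
\sup_ss^{k/2}\|D^k\psi(s)\|_2+\int_0^\infty\big(\|D\psi\|_2^2+\|\psi\|_\infty^2\big)ds\le C_k .\label{heat}
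\end{gather}
By \eqref{str}, with $\mathcal R\phi=-i\mu\Im(\bar\phi\psi_j)\psi_j$,
$$(\p_s-D_jD_j-\mathcal R)\psi_\alpha=0,\qquad(\p_s-D_jD_j-\mathcal R)w=i\mu\,\psi_j\psi_j\bar\psi_s .$$
Equation \eqref{SM} says that $w(0)=0$. The maximum principle and \eqref{heat} give
\begin{equation}\label{max}
|\psi(s)|\le Ce^{s\Delta}|\psi(0)|,\qquad|w(s)|\le C\int_0^se^{(s-\sigma)\Delta}\big(|\psi|^2|\psi_s|\big)(\sigma)\,d\sigma .
\end{equation}

We need a class of solutions closed under limits. A \emph{caloric solution} on an interval $I$ consists of the following.
\begin{itemize}
\item A weak solution $u$ of \eqref{SM}, continuous into every $L^p_{loc}$, $p<\infty$, with $E(u(t))\le\bar E$ and $S_J(u)<\infty$ for compact $J\subset I$.
\item Fields $\psi_\alpha,A_\alpha$ on $\{s>0\}$, locally bounded with all their $(s,x)$ derivatives. They satisfy \eqref{str} as distributions, and \eqref{Aint}--\eqref{max} for almost every $t$, with the same constants.
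\item For almost every $t$, an orthonormal frame along $u(t)$ in which $\nabla u(t)$ has coordinates $\psi(0,t)$ and the connection is $A(0,t)$. Here $\psi(s,t)\to\psi(0,t)$ in $L^2$ as $s\to0$.
\end{itemize}
For $\Ht$ one has $C=1$ in \eqref{max}, and the covariant energy estimates of \cite{Tao} derive \eqref{heat} from \eqref{str} and \eqref{max}. Thus for $\Ht$ the constants of a caloric solution depend only on its own energy.

\section{The main theorem}\label{s:main}

We say that $u_n$ \emph{converges} to $U$ on $I$ if $u_n\to U$ in $C_{loc}(I;L^2_{loc})$ and $|\nabla u_n|\to|\nabla U|$ in $L^2_{loc}(I\times\R^2)$. A family of maps on $\R^2$ is \emph{precompact} if every sequence in it has a subsequence $f_n\to f$ in $L^2_{loc}$ with $|\nabla f_n|\to|\nabla f|$ in $L^2(\R^2)$. A solution $U$ is \emph{almost periodic} if the maps $\gamma(t)U(t,x(t)+\lambda(t)\,\cdot)$ form a precompact family for some $\gamma(t),x(t),\lambda(t)$.

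\begin{theorem}\label{T1}
Let $u_n$ be smooth solutions on intervals $I_n$, with $E(u_n)\le\bar E<E_*$ and $S_{I_n}(u_n)\to\infty$. Then rescalings of a subsequence converge on $\R$ to a nonconstant almost periodic solution $U$. Its energy is constant, and $S_J(U)$ is finite for bounded intervals $J$ and infinite for half-lines.
\end{theorem}

We say that a smooth solution \emph{scatters} if it is global, $S_\R(u)<\infty$, and $e^{-it\Delta}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$. Let $[u]_{BMO}$ be the supremum over discs $B$ of the mean of $d(u(x),u(y))$ on $B\times B$.

\begin{theorem}\label{T2}
For each $\bar E<E_*$ there are $\delta,C>0$ such that every smooth solution on $I$ with $E(u)\le\bar E$ and $\sup_{t\in I}[u(t)]_{BMO}\le\delta$ satisfies $S_I(u)\le C$. If $I$ is its maximal interval, then $u$ scatters.
\end{theorem}

For maps into $\Ht$, with polar coordinates $(r,\theta)$ about $Q$, the conserved mass and momentum are
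$$\mathcal M=\int(\cosh r-1)\,dx,\qquad\mathcal P=\int(\cosh r-1)\nabla\theta\,dx .$$

\begin{theorem}\label{T3}
{\rm(a)} There is a universal $\varepsilon_0>0$ such that all smooth data with values in $\Ht$ and
\begin{equation}\label{G}
E-|\mathcal P|^2/\mathcal M\le\varepsilon_0
\end{equation}
give scattering solutions, with $S_\R(u)\le C(E)$.

{\rm(b)} For either target, let $f:\R^2\to\mathbb C$ be Schwartz with $\frac12\|f\|_2^2<E_*$. Then the solution with data $\exp_Q\big(|\xi|^{-1}e^{ix\cdot\xi}f\big)$ scatters for all large $|\xi|$.
\end{theorem}

We make three comments.
\begin{itemize}
\item Theorem \ref{T1} applies to any single solution that blows up or fails to scatter. For $\St$, it shows that the scattering threshold is exactly $\|\mathsf R\|_2^2$ unless there is an almost periodic solution of smaller energy.
\item Theorem \ref{T2} allows all the energy to lie in one frequency shell. For $\St$ it fails for every $\bar E>E_*$, because the solitary waves of \cite{Wei} tend uniformly to $Q$.
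\item The data in (b) have energy tending to $\frac12\|f\|_2^2$. For $\Ht$ they satisfy \eqref{G}, which therefore places no bound on the energy.
\end{itemize}

Call a compact interval $J$ a \emph{window} for $u$ if $S_J(u)=1$. Theorem \ref{T1} is a consequence of the next statement.

\begin{proposition}\label{P1}
Caloric solutions have constant energy. Let $u_n$ be caloric solutions with consecutive windows $J^i_n$, where $i\in\mathbb N$ or $i\in\mathbb Z$, each defined for large $n$. After passing to a subsequence, the indices $i$ split into finitely many classes, each with a mass $m\ge c(\bar E)>0$, such that:

{\rm(a)} The sum of the masses is at most $\liminf2E(u_n)$.

{\rm(b)} For at least one infinite class, rescalings of $u_n$ converge to a caloric solution $U$ with $2E(U)=m$. Each rescaled window of this class converges to an interval of positive length on which $S(U)\ge c(\bar E)$. The solution $U$ is defined on the interior of the convex hull of these intervals.
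\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal C$ be the set of caloric solutions which are limits of rescalings of subsequences of $u_n$. It is closed under rescaling and, by a diagonal argument, under the limits in Proposition \ref{P1}. By that proposition, $S$ is unbounded on $\mathcal C$. Let $E_c$ be the infimum of those $E$ for which $S$ is unbounded on $\{U\in\mathcal C:E(U)\le E\}$.

Suppose that $U_n\in\mathcal C$, that $\limsup E(U_n)\le E_c$, and that $S(U_n)\to\infty$ on both sides of times $t_n$. Apply Proposition \ref{P1} with $i\in\mathbb Z$ and with $t_n$ the common endpoint of $J_n^0$ and $J_n^1$. The limit $U$ has $S(U)=\infty$, so $E(U)\ge E_c$. By (a) there is only one class, and $E(U_n)\to E(U)=E_c$. Hence the rescaled $t_n$ converge to an interior time $t_\infty$, and $S(U)=\infty$ on both sides of it. The rescaled maps $U_n(t_n)$ converge to $U(t_\infty)$ in $L^2_{loc}$ with no loss of energy, so the norms of their gradients converge in $L^2$.

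Such a sequence exists by the definition of $E_c$, and we fix its limit $U$. Applying the last paragraph to $U_n=U$ and arbitrary times $t_n$ shows that $U$ is almost periodic. One can take for $B(x(t),\lambda(t))$ a smallest disc containing half of the energy.

Suppose that the interval of $U$ has a finite endpoint $T$. Since $t_\infty$ is always interior, $\lambda(t)^2\lesssim|T-t|$. Hence $|\nabla U(t)|\to0$ in $L^1_{loc}$, and $U(t)$ tends in $L^p_{loc}$ to a constant $a$ as $t\to T$. (For $\Ht$ we use the local bounds at the end of Section \ref{s:narrow}.) Let $m$ be $1-\cos d(U,a)$ or $\cosh d(U,a)-1$, and let $m_R(t)=\int\chi(x/R)m\,dx$ with a cutoff $\chi$. By \eqref{SM},
$$|m_R'|\lesssim R^{-1}\Big(\int_{|x|\le2R}m+m^2\Big)^{1/2},\qquad m_R(T)=0 .$$
The Poincar\'e and Trudinger inequalities give $\int_{|x|\le R}m^p\lesssim R^{2+\epsilon}$ for $R\ge1$ and fixed $p$, $\epsilon>0$, uniformly for $t$ near $T$. Therefore $m_R\lesssim R^\epsilon$. Then $\int_{|x|\le2R}m^2\le(\int m)^{3/4}(\int m^5)^{1/4}\lesssim R^{1/2+\epsilon}$, and a second application gives $m_R\lesssim R^{-1/2}$. So $U$ is constant near $T$, which is false.
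\end{proof}

\section{Estimates for the connection}\label{s:conn}

In this section $t$ is fixed. Let $P_M$, $M\in2^{\mathbb Z}$, be the Littlewood--Paley projections. Put $\omega_s(x)=s^{-1}\langle x/\sqrt s\rangle^{-4}$, $\kappa(y)=\min(y,1/y)^{1/4}$, and
\begin{equation}\label{adef}
\fa_s=\sum_M\kappa(M\sqrt s)\,M^{-1}\,\omega_s*|P_M\psi(0)|^2,\qquad\fa=\int_0^\infty\fa_s\frac{ds}s .
\end{equation}
Note that $\fa_s(x)\lesssim\langle(x-y)/\sqrt s\rangle^4\fa_s(y)$.

\begin{lemma}\label{L1}
For $k\ge0$ and $f\in\{\psi,D\psi,\psi_t\}$,
\begin{gather}
s^k|\nabla^kf(s)|^2\lesssim\omega_s*|f(s/2)|^2,\label{int}\\
\|\psi(s)-e^{s\Delta}\psi(0)\|_1\lesssim s^{1/2},\label{lin}\\
\omega_s*|\psi(s)|^2\lesssim s^{-1/2}\fa_s,\qquad|\nabla^k\p_sA|\lesssim s^{-1-k/2}\fa_s .\label{maj}
\end{gather}
In particular $|A|\lesssim\fa$.
\end{lemma}

\begin{proof}
By \eqref{Aint}, \eqref{heat} and Sobolev's inequality, $\|A(s)\|_2\lesssim1$ and $|\nabla^kA|+|\nabla^k\psi|\lesssim s^{-(k+1)/2}$. Each $f$ solves a homogeneous linear system $(\p_s-D_jD_j)f=O(\psi^2)f$. The maximum principle and interior parabolic estimates give \eqref{int}.

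Next write
\begin{equation}\label{duh}
(\p_s-\Delta)\psi=2i\dv(A\psi)+O(W|\psi|),\qquad W=|\nabla A|+|A|^2+|\psi|^2 .
\end{equation}
Let $\epsilon(s)=s^{1/2}(\|D\psi\|_2+\|\psi\|_\infty)$ and $\delta(s)=\epsilon(s)+\int_s^\infty(s/\sigma)^{1/2}\epsilon(\sigma)\,d\sigma/\sigma$. Then $\delta$ is bounded in $L^2\cap L^\infty(ds/s)$, and \eqref{Aint} gives $\|A\|_\infty+\|W\|_2\lesssim s^{-1/2}\delta$. Duhamel's formula gives \eqref{lin}.

Fix $s$ and $x_0$, and let $\|\cdot\|_\omega$ be the $L^2$ norm with weight $\omega_s(\cdot-x_0)$. Heat kernels of time at most $s$ are bounded for this norm. Also $e^{\tau\Delta}(W|\psi|)\lesssim\tau^{-1/2}\|W\|_2(e^{\tau\Delta}|\psi|^2)^{1/2}$. Hence $z(\sigma)=\sigma^{3/8}\|\psi(\sigma)\|_\omega$ satisfies, for $\sigma\le s$,
$$z(\sigma)\lesssim\sigma^{3/8}\|e^{\sigma\Delta}\psi(0)\|_\omega+\int_0^\sigma k(\tau/\sigma)\,\delta(\tau)z(\tau)\frac{d\tau}\tau,\qquad k(y)=\frac{y^{1/8}}{(1-y)^{1/2}} .$$
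We have $k\in L^{3/2}(dy/y)$. Split $(0,s]$ into boundedly many intervals on which $\delta$ is small in $L^3(d\tau/\tau)$. It follows that $\sup z$ is bounded by a multiple of the supremum of the first term. Since $\|e^{\sigma\Delta}P_M\psi\|_\omega\lesssim\langle\sigma M^2\rangle^{-1}\|P_M\psi\|_\omega$, we obtain
$$\|\psi(s)\|_\omega\lesssim\sum_M\min\big(1,(M\sqrt s)^{-3/4}\big)\|P_M\psi(0)\|_\omega .$$
Cauchy--Schwarz gives the first part of \eqref{maj}. The second follows from \eqref{Aint} and \eqref{int}.
\end{proof}

\begin{lemma}\label{L2}
Let $\ell=\|\psi(0)\|_4$ and $\Omega(s)=\int|w||\psi_s|\,dx$. Uniformly in $s$,
\begin{gather}
\|A(s)\|_4^2+\|\nabla A(s)\|_2+\|A_t(s)\|_2+s^{-1/2}\|A(0)-A(s)\|_2\lesssim\ell^2,\label{A4}\\
\|\psi_s(s)\|_4+\|\psi_t(s)\|_4\lesssim s^{-1/2}\ell,\qquad\|\psi_t(s)\|_2\lesssim s^{-1/2},\label{pt}\\
\|w(s)\|_{4/3}\lesssim s^{1/2}\ell^3,\qquad\|\Omega\|_{L^2\cap L^\infty(ds/s)}\lesssim\ell^4 .\label{Om}
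\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal G^2=\int|D\psi|^2ds$. We show that $\|\mathcal G\|_4\lesssim\ell$ by the duality argument of \cite[Ch.~IV]{Ste}. Bochner's formula gives
$$(\p_s-\Delta)|\psi|^2\le-2|D\psi|^2+C\|\psi\|_\infty^2|\psi|^2 .$$
Integrate this against $e^{s\Delta}f$, where $f\ge0$ and $\|f\|_2=1$. We get
$$\iint|D\psi|^2e^{s\Delta}f\lesssim\ell^2+\int\sup_s|\psi|\ \mathcal G\,\Big(\int|\nabla e^{s\Delta}f|^2ds\Big)^{1/2}dx\lesssim\ell^2+\ell\|\mathcal G\|_4 .$$
Since $|D\psi(2s)|^2\lesssim e^{s\Delta}|D\psi(s)|^2$, the left side dominates $\int\mathcal G^2f$. This proves the claim. To have $\|\mathcal G\|_4<\infty$ in advance, start the flow at $s_0>0$ and then let $s_0\to0$.

Put $b=\bar\psi_s\psi$ and $g(s)=\|b\|_2$. By \eqref{int} and the maximal theorem, $\int(\|b\|_2^2+\|s\nabla^2b\|_2^2)\,ds\lesssim\ell^4$. Plancherel's theorem and $\int|\xi|^2(1+s|\xi|^2)^{-2}ds=1$ give $\|\nabla A\|_2\lesssim\ell^2$. The bounds for $A(0)-A(s)$ and for $\|A\|_4^2\lesssim\|A\|_2\|\nabla A\|_2$ follow.

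By \eqref{max}, we have $\|w\|_1\lesssim1$, $\|w\|_\infty\lesssim1/s$, and
$$\|w(s)\|_4\lesssim\int_0^s(s-\sigma)^{-3/4}g(\sigma)\,d\sigma,\qquad\|w(s)\|_{4/3}\lesssim\ell\int_0^sg .$$
With \eqref{int}, the bound $g\lesssim\ell\sigma^{-3/4}$ and Hardy's inequality, these give \eqref{pt}, \eqref{Om} and $\|s^{-1/4}w\|_{L^2_sL^4_x}\lesssim\ell^2$. Finally $\|s^{1/4}\psi_s\|_{L^2_sL^4_x}\lesssim1$ and $|A_t|\lesssim\mathcal G^2+\int|\psi_s||w|\,ds$, which bounds $A_t$.
\end{proof}

By \eqref{str}, $D_t\psi=i(D_jD_j+\mathcal R)\psi+Dw$ for $s>0$. Lemma \ref{L2} allows us to let $s\to0$. Thus every caloric solution satisfies
\begin{equation}\label{MSM}
(i\p_t+\Delta+2iA\cdot\nabla+i\dv A)\psi=V\psi,
\end{equation}
$$V\psi=(A_t+|A|^2)\psi+\mu\Im(\bar\psi_1\psi_2)\,(i\psi_2,-i\psi_1).$$
The matrix $V$ is Hermitian, and $\|V\|_2\lesssim\|\psi\|_4^2$.

\section{Bilinear estimates}\label{s:bil}

From now on norms are over space-time unless a time is shown. Let $J$ be compact and $S=S_J(u)\le L$. \emph{In this and the next two sections constants may also depend on $L$.} Write $P_N=P_N^1+P_N^2$, where $|\xi_j|\sim N$ on the support of $P^j_N$. When $j$ is understood, $\langle\!\langle f\rangle\!\rangle(t,x_j)$ denotes the integral of $f$ in the other space variable.

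\begin{proposition}\label{P2}
Let $\phi\in L^\infty_tL^2_x\cap L^4$ solve $(i\p_t+\Delta+2iA\cdot\nabla)\phi=H\in L^{4/3}$ on $J$. For $t_0\in J$ put
$$\Lambda^2=\|\phi(t_0)\|_2^2+\big(\|H\|_{4/3}+S^{1/2}\|\phi\|_4\big)\big(\|H\|_{4/3}+\|\phi\|_4\big).$$
There are numbers $a_N(\phi)$ with $\sum a_N(\phi)^2\lesssim\Lambda^2$ such that, with $a_M=a_M(\psi)$,
\begin{gather}
\sup_h\iint\langle\!\langle|P^j_N\phi|^2\rangle\!\rangle(t,x_j)\,\langle\!\langle|P_M\psi|^2\rangle\!\rangle(t,x_j+h)\lesssim\frac{a_N(\phi)^2a_M^2}N\quad(M\ll N),\label{bil}\\
\sup_hN\iint\fa(t,x+h)\,|P_N\phi|^2\lesssim a_N(\phi)^2 .\label{kato}
\end{gather}
Both estimates also hold for free waves $v$, with $\|P_Nv(0)\|_2$ in place of $a_N(\phi)$. Moreover, there is an absolutely continuous measure $\nu$ with $\nu(J)\lesssim\Lambda^2$ and
\begin{equation}\label{var}
\|e^{-it'\Delta}\phi(t')-e^{-it\Delta}\phi(t)\|_2^2\le\nu([t,t']).
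\end{equation}
For $\phi=\psi$ one has $\Lambda\lesssim1$.
\end{proposition}

\begin{proof}
The last claim follows from \eqref{A4} and \eqref{MSM}. Let $P=P_N^j$ and $B=P_{\le N/C_0}A$, with $C_0$ large, so that $|B|\lesssim N/C_0$. Then $f=P\phi$ solves $(i\p_t+\Delta+2iB\cdot\nabla)f=F$, where
$$F=P(H+2i\phi\dv A)+2i[B,P]\cdot\nabla\tilde P_N\phi-2iP(\tilde P_N\phi\,\dv B)-2iP\dv((A-B)\phi)$$
and $\tilde P_N$ is a wider projection. The commutator is bounded pointwise by the product of the maximal functions of $\nabla A$ and $\tilde P_N\phi$. Also $\sum N^2\|A-B\|_2^2\lesssim\|\nabla A\|_2^2$. The Littlewood--Paley and Fefferman--Stein inequalities therefore give
$$\Big\|\Big(\sum_{N,j}|F|^2\Big)^{1/2}\Big\|_{4/3}\lesssim\|H\|_{4/3}+S^{1/2}\|\phi\|_4 .$$
Let $a_N(\phi)^2$ be the sum over $j$ of
$$\sup_t\|f(t)\|_2^2+\iint\big(|F|+|\nabla B||f|\big)\Big(|f|+\frac{|\nabla f|}N\Big)+\sum_{M>N/C_0}\frac NM\|P_M\psi\|_4^2\|f\|_4^2 .$$
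The sum of the second terms is $O(\Lambda^2)$ by the same inequalities. The third terms are summed by Schur's test and $\sum\|P_N\phi\|_4^4\lesssim\|\phi\|_4^4$. The first terms are controlled by their values at $t_0$ and the second terms, through the first of the following identities. We take $j=1$ and $p=2\Im(\bar f\p_1f)$:
\begin{align*}
\p_t|f|^2&=-2\dv\big(\Im(\bar f\nabla f)+B|f|^2\big)+2|f|^2\dv B+2\Im(\bar fF),\\
\p_tp&=-4\p_k\Re(\p_1\bar f\,\p_kf)+\p_1\Delta|f|^2-2\dv(Bp)-2\p_1\Re(\bar fF)\\
&\qquad+O\big((|F|+|\nabla B||f|)|\nabla f|\big).
\end{align*}

Let $M\le N/C_0$, and let $X<\infty$ be the left side of \eqref{bil}. Put $Y=\int_{-\infty}^{x_1+h}\langle\!\langle|P_M\psi|^2\rangle\!\rangle$, so that $Y\lesssim a_M^2$ and $\p_1Y\lesssim Ma_M^2$. Differentiate $\int pY\,dx$ in time, using the first identity for $P_M\psi$. A derivative acts on $f$ or $P_M\psi$ as $N$ or $M$ times convolution with an integrable kernel. Hence
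$$\iint|\p_1f|^2\,\p_1Y\lesssim Na_N(\phi)^2a_M^2+\big(M^2+NM+N^2/C_0\big)X .$$
The function $Nf$ is such a convolution of $\p_1f$, so the supremum in $h$ of the left side dominates $N^2X$. This proves \eqref{bil}. For free waves take $B=F=0$.

Bernstein's inequality in the other variable turns \eqref{bil} into
\begin{equation}\label{bil2}
\sup_h\iint|P_N\phi|^2\,|P_M\psi(t,x+h)|^2\lesssim\frac MN\,a_N(\phi)^2a_M^2 .
\end{equation}
Insert this in \eqref{adef}, and use H\"older's inequality for $M>N/C_0$. This gives \eqref{kato}.

To prove \eqref{var}, pair the equation for $f$ with $\tilde P_Nv$ on $[t,t']$, where $v$ is a free wave of norm one, and sum. The terms $F$ are handled by the Strichartz estimate. We have $|B|\lesssim\omega_{N^{-2}}*\fa$. So by Cauchy--Schwarz and \eqref{kato} for $v$, the transport terms are bounded by a multiple of
$$\Big(\sum_{N,j}N^{-1}\int_t^{t'}\!\!\int|B||\nabla f|^2\Big)^{1/2}.$$
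On all of $J$ this is $O(\Lambda)$, by \eqref{kato} for $\phi$.
\end{proof}

We record three consequences.

First, let $v$ be a free wave of norm $O(1)$ with $|\xi_j|\sim|\xi|\sim N$ on its spectrum. Suppose that $|v(t)|\gtrsim1/d$ on a disc $\mathcal B(t)$ of radius about $d$, for $t\in J'\subset J$. Then for $M\ll N$, \eqref{bil} and \eqref{bil2} give
\begin{equation}\label{tube}
\sup_h\,d^{-2}\int_{J'}\int_{\mathcal B(t)+h}|P_M\psi|^2\lesssim\frac{a_M^2}N\min(M,1/d).
\end{equation}

Second, as in \cite{KT}, cut $J$ into $4^k$ intervals of equal $\nu$ measure. On each, replace $\phi$ by its free evolution from the left endpoint, and call the result $\phi^{(k)}$. The Strichartz estimate gives $\|\phi^{(k+1)}-\phi^{(k)}\|_4\lesssim2^{-k/2}\Lambda$. Hence
\begin{equation}\label{step}
\|\phi-\phi^{(k)}\|_4\lesssim2^{-k/2}\Lambda,\qquad\|\phi\|_{L^\infty_tL^2_x}+\|\phi\|_4\lesssim\Lambda .
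\end{equation}

Third, $\psi\in C(J;L^2)$. The orthonormal frames along $u(t)$ are bounded in $W^{1,p}_{loc}$ for $p<2$, because $\psi(t)$ and $A(t)$ are bounded in $L^2$. Taking limits in $t$ shows that $|\nabla u(t)|=|\psi(t)|$ for every $t$.

\section{Profiles: conservation of mass}\label{s:mass}

The symmetries $g=(t_0,x_0,\xi,\lambda)$ of the free equation act by
$$(g^{-1}f)(t,x)=\lambda e^{-i(\xi\cdot x+|\xi|^2t)}f\big(t_0+\lambda^2t,\ x_0+\lambda(x+2\xi t)\big).$$
Consider caloric solutions $u_n$ on compact intervals $J_n$, with $S_{J_n}(u_n)\le L$. We pass to subsequences freely. A \emph{frame} now means a sequence $g_n$ with $t_0\in J_n$. Two frames are \emph{equivalent} if $g_n^{-1}g_n'$ converges. They are \emph{orthogonal} if it leaves every compact set, in which case it tends weakly to zero on free waves. A frame is \emph{narrow} if $|\xi|\to\infty$. It is \emph{broad} if $\xi$ is bounded, and then it is equivalent to one with $\xi=0$.

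Bounded sets of free waves are precompact in $L^2_{loc}(\R^3)$. By \eqref{step}, $g_n^{-1}(1_{J_n}\psi_n)$ therefore converges in $L^2_{loc}(\R^3)$ along a subsequence. Its limit $\Psi\in L^\infty_tL^2_x\cap L^4$ is the \emph{profile} of the frame.

\begin{lemma}\label{L3}
There is $c_0=c_0(\bar E)>0$ such that every window $J$ admits $g$ with $t_0\in J$ and $\|g^{-1}(1_J\psi)\|_{L^2([-1,1]^3)}\ge c_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of windows with $g_n^{-1}(1_{J_n}\psi_n)\rightharpoonup0$ in $L^4$ for every choice of $g_n$. By \eqref{step}, $|\langle\psi_n,|\psi_n^{(k)}|^2\psi^{(k)}_n\rangle|\ge\frac12$ for a fixed $k$.

We use the linear profile decomposition \cite{MV,BV}. Up to an arbitrarily small error in $L^4$, a bounded sequence of free waves is a finite sum $\sum g_n^lv^l$, with $\|(g_n^lv^l)(g_n^{l'}v^{l'})\|_2\to0$ for $l\ne l'$. Apply it to the $4^k$ free waves in $\psi_n^{(k)}$. Up to a small error in $L^{4/3}$, the function $|\psi_n^{(k)}|^2\psi_n^{(k)}$ is a finite sum of terms $|g^l_nv^l|^2g_n^lv^l$ restricted to intervals. The pairing of $\psi_n$ with each of these tends to zero, a contradiction.
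\end{proof}

Caloric solutions can be rescaled, so for a single frame we may assume that $g_n$ is a pure boost. We often drop the index $n$. Then $\varphi=g_n^{-1}\psi_n$ solves
\begin{equation}\label{boost}
\p_t\varphi=i\Delta\varphi-2\dv(A\varphi)+\varphi\dv A-i(V+2\xi\cdot A)\varphi,
\end{equation}
with coefficients evaluated at $(t,x+2\xi t)$.

For a narrow frame the potential $\xi\cdot A$ is large, and we split it. Let $N=|\xi|$, $\Gamma>1$, $s_-=(\Gamma/N)^2$, $s_+=\Gamma^{-2}$, and
$$A^{mid}=P_{\le N/100}\big(A(s_-)-A(s_+)\big),\qquad A^{low}=P_{\le N/100}A(s_+).$$
By \eqref{A4}, $N(A-A^{mid}-A^{low})$ is bounded in $L^2$ for fixed $\Gamma$. Let $\varphi^\flat=P_{\le N/4}\varphi$. It comes from frequencies of $\psi$ of size $N$, so \eqref{kato} and \eqref{bil2} apply to it. When $A^{mid}\varphi$ or $A^{low}\varphi$ is paired with a function of bounded spectrum, $\varphi$ may be replaced by $\varphi^\flat$.

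\begin{lemma}\label{L4}
On a bounded time interval, let $\zeta=\zeta_n$ satisfy $|\zeta|\le C'\langle x\rangle^{-4}$, $\|\zeta\|_4\lesssim1$, and $\sup_h\iint|\zeta|^2|P_M\psi(t,x+2\xi t+h)|^2\lesssim a_M^2M/N$ for $M\ll N$. Then
$$\limsup_nN\iint|A^{mid}||\varphi^\flat||\zeta|\le\eta(\Gamma),$$
where $\eta(\Gamma)\to0$ as $\Gamma\to\infty$, and $\eta$ does not depend on $C'$.
\end{lemma}

\begin{proof}
By \eqref{maj}, \eqref{kato} and Cauchy--Schwarz, it suffices to bound $N\iint|\zeta|^2\int_{s_-}^{s_+}\fa_s\,ds/s$, uniformly over translations. Assume that $a_M\to a_M^\infty$ for each $M$. Then $(a_M^\infty)\in\ell^2$. Fix $M_1$ and split the sum in \eqref{adef}.

The terms $M\le M_1$ contribute at most $C\sum_M\min(1,(M/\Gamma)^{1/4})(a_M^\infty)^2$ in the limit. The terms $M_1<M\ll N$ contribute $O(C'^2/M_1)$. This follows from \eqref{tube} with $d=1$ and a free wave with spectrum in a small disc about $\xi$. The terms $M\gtrsim N$ contribute $O(\Gamma^{-1/4})$, by H\"older's inequality and the factor $\kappa$. Now let $M_1\to\infty$.
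\end{proof}

\begin{proposition}\label{P3}
If $t_n,t_n'$ are bounded in the coordinates of a frame, and $\varphi_n(t_n)\rightharpoonup f$ and $\varphi_n(t_n')\rightharpoonup f'$, then $\|f\|_2=\|f'\|_2$.
\end{proposition}

\begin{proof}
Let $\Pi=P_{\le R}$, let $\chi$ be a cutoff to $|x|\lesssim R'$, and let $\mathcal T=\Pi\chi\Pi$. This operator is compact, so
$$\langle\mathcal Tf',f'\rangle-\langle\mathcal Tf,f\rangle=\lim_n2\Re\int_{t_n}^{t_n'}\langle\p_t\varphi,\mathcal T\varphi\rangle\,dt .$$
We let $n$, $R'$, $R$, $\Gamma$ tend to infinity in this order. The Laplacian contributes $O(R/R')$.

Put $\tilde V=V+2\xi\cdot(A-A^{mid}-A^{low})$. For a broad frame take $\xi=0$. Let $\tilde V_\infty\in L^2$ and $A_\infty\in L^4$ be the weak limits of $\tilde V$ and $A$. Then $\tilde V_\infty$ is Hermitian and $\nabla A_\infty\in L^2$. Since $\varphi\to\Psi$ in $L^2_{loc}$, after $n,R'\to\infty$ these coefficients contribute
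$$2\Re\int\Big(2\langle A_\infty\Psi,\nabla\Pi^2\Psi\rangle+\langle(\dv A_\infty-i\tilde V_\infty)\Psi,\Pi^2\Psi\rangle\Big)dt .$$
This tends to zero as $R\to\infty$, because $\dv[\Pi,A_\infty]\Psi\to0$ in $L^{4/3}$ by the commutator lemma of \cite{DL}.

For a narrow frame two terms remain. The function $|\mathcal T\varphi|$ is dominated by a convolution of $|\varphi^\flat|$ with a kernel of mass $O(1)$. So Lemma \ref{L4} bounds the term $A^{mid}$ by $\eta(\Gamma)$, uniformly in $R$ and $R'$. Since $A^{low}$ is real, its contribution is at most
$$C\iint|[\Pi,\xi\cdot A^{low}]\varphi^\flat|\,|\Pi\varphi^\flat| .$$
By \eqref{maj}, $|A^{low}(x)-A^{low}(y)|\lesssim\Gamma|x-y|\langle\Gamma(x-y)\rangle^4\fa(x)$. Hence \eqref{kato} bounds this term by $O(\Gamma/R)$.
\end{proof}

We call $\|f\|_2^2$ the \emph{mass} of the frame. It depends only on the equivalence class, and it equals $\|\Psi(t)\|_2^2$ for almost every $t$ in the limit interval. Taking a constant sequence shows that caloric solutions conserve energy.

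\section{Profiles: no refocusing}\label{s:nr}

The point of the next result is that its conclusion does not involve $L$.

\begin{proposition}\label{P4}
The masses of pairwise orthogonal frames have sum at most $\liminf2E(u_n)$.
\end{proposition}

\begin{proof}
Let $v_n$ be the free wave which equals $\psi_n$ at the left endpoint of $J_n$. Given a frame, let $g_n^{-1}v_n\rightharpoonup v$. By Bessel's inequality it suffices to show that the mass $m$ of the frame is at most $\|v(0)\|_2^2$.

Assume again that $g_n$ is a boost, with $\xi=0$ in the broad case. Let $\alpha_n$ be the left endpoint. If $\alpha_n$ is bounded, use Proposition \ref{P3}. So let $\alpha_n\to-\infty$, and let $\Psi(t)$ be the weak limit of $\varphi_n(t)$ at negative integers $t$. By \eqref{var}, $e^{-it\Delta}\Psi(t)$ has finite quadratic variation. It thus converges in $L^2$ as $t\to-\infty$ to some $f_-$, and $\|f_-\|_2^2=m$.

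\emph{A test wave.} For a function $\beta(t,\eta)$ put
$$Z[\beta](t,x)=\frac1{2|t|}e^{i|x|^2/4t}\beta\Big(t,\frac x{2t}\Big).$$
For $b\in L^2$ we have $e^{-it\Delta}Z[b](t)\to\mathcal Ub$ as $t\to-\infty$, where the unitary map $\mathcal U$ is a multiple of the inverse Fourier transform. The boost of $Z[b]$ is $Z[b(\cdot-\xi)]$.

Fix $b\in C_c^\infty(\R^2\setminus0;\mathbb C^2)$, and let constants depend on it. Put $N=1+|\xi|$. Cover $\xi+\operatorname{supp}b$ by boundedly many small discs. By stationary phase, each disc carries a free wave $v^l$ as in \eqref{tube} such that $|v^l(t,2t\eta)|\gtrsim1/|t|$ for $\eta$ in the disc and $t\le-T_0(b)$.

For $\Gamma>1$ and an integer $T\ge T_0$, define on $[\alpha_n,-T]$
$$s(t)=(t/\Gamma)^2,\qquad\Theta(t,\eta)=-\int_{-T}^t2\eta\cdot A\big(s(t'),t',2t'\eta\big)\,dt',$$
$$\beta=b(\eta-\xi)e^{i\Theta},\qquad z=Z[\beta].$$
For $s\ge s(t)$, the function $\fa_s(t)$ varies by at most a factor $C\Gamma^4$ on a disc of radius $|t|$. So \eqref{maj} and \eqref{kato} give, on $\xi+\operatorname{supp}b$ and for $k\le2$,
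\begin{equation}\label{Th}
|\nabla_\eta^k\Theta|\le C_\Gamma\sum_lN\iint\fa\,|v^l|^2\le C_\Gamma .
\end{equation}
A direct computation gives
\begin{equation}\label{zeq}
(i\p_t+\Delta+2iA\cdot\nabla)z=Z\Big[-2\eta\cdot\big(A(0)-A(s(t))\big)\beta+\frac{\Delta_\eta\beta}{4t^2}+\frac itA\cdot\nabla_\eta\beta\Big].
\end{equation}

\emph{The pairing is almost constant.} Let $\phi$ be the sum of boundedly many $P_{N'}\psi$, $N'\sim N$, with total symbol $1$ near $\xi+\operatorname{supp}b$. In the narrow case take the symbol to be $1$ on $N/2\le|\eta|\le2N$. The proof of Proposition \ref{P2} and the bound $N\|A-B\|_2\lesssim1$ show that $(i\p_t+\Delta+2iA\cdot\nabla)\phi$ is bounded in $L^{4/3}$.

Integrate $\p_t\langle\phi,z\rangle$ over $[\alpha_n,-T]$. The source of $\phi$ and the term with $\dv A$ contribute $O(\|z\|_4)=O(T^{-1/4})$. The last two terms of \eqref{zeq} contribute at most $C_\Gamma T^{-1/2}$, by \eqref{Th} and because $A\phi$ is bounded in $L^2$. By \eqref{maj}, \eqref{kato} and Cauchy--Schwarz, the first term contributes at most a multiple of the square root of
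$$N\iint|z|^2\int_0^{s(t)}\fa_s\frac{ds}s .$$
Insert \eqref{adef}. There are three cases.
\begin{itemize}
\item The frequencies $M\gtrsim N$ give $O(\|z\|_4^2)=O(T^{-1/2})$ in total.
\item If $M\ll N$ and $|t|\le\Gamma^{1/2}/M$, only $s\le\Gamma^{-1}M^{-2}$ occur. The factor $\kappa$ and \eqref{bil2} for the $v^l$ give $O(\Gamma^{-1/8}a_M^2)$.
\item If $M\ll N$ and $|t|\sim d\ge\Gamma^{1/2}/M$, then \eqref{tube} gives $O(a_M^2/(Md))$. The sum over dyadic $d$ is $O(\Gamma^{-1/2}a_M^2)$.
\end{itemize}
Altogether,
$$|\langle\phi,z\rangle(-T)-\langle\phi,z\rangle(\alpha_n)|\lesssim\Gamma^{-1/16}+C_\Gamma T^{-1/4}.$$

\emph{Conclusion.} At $t=-T$ we have $\Theta=0$. So the first pairing tends to $\langle f_-,\mathcal Ub\rangle$ as $n\to\infty$ and then $T\to\infty$. By \eqref{Th}, $\beta(\alpha_n,\xi+\cdot)$ converges in $L^2$ along a subsequence to some $b'$ with $|b'|=|b|$. So the second pairing tends to $\langle v(0),\mathcal Ub'\rangle$. Letting $\Gamma\to\infty$ last, we obtain $|\langle f_-,\mathcal Ub\rangle|\le\|v(0)\|_2\|b\|_2$. The functions $b$ are dense, so $m\le\|v(0)\|_2^2$.
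\end{proof}

\section{Profiles: the narrow case}\label{s:narrow}

Write $\rho_s=|\psi(s)|^2$. Call a narrow frame \emph{isolated} if, after rescaling it to a boost, for all $s>0$ and $T<\infty$,
\begin{equation}\label{iso}
N\int_{J_n\cap[-T,T]}(\omega_s*\rho_s)(t,2\xi t)\,dt\to0,\qquad N=|\xi| .
\end{equation}

\begin{lemma}\label{L5}
The profile of an isolated frame satisfies $\|\Psi\|_4\le C(\bar E)$, independently of $L$.
\end{lemma}

\begin{proof}
We show that $\Psi$ solves \eqref{NLS} up to a phase. We work on a bounded time interval, and constants may depend on it and on $L$. Let $\xi/N\to e$. Dividing $\p_1\psi_2-\p_2\psi_1=O(|A||\psi|)$ by $N$ gives $\Psi=e\Psi_0$ with $\Psi_0$ scalar. Hence $\Im(\bar\psi_1\psi_2)\rightharpoonup0$ in the moving coordinates. By \eqref{kato} for a free wave,
\begin{equation}\label{aloc}
\iint_{|x|\le1}\fa(t,x+2\xi t+h)\lesssim1/N\quad\text{for all }h.
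\end{equation}
So $A\to0$ in $L^2_{loc}$, and $\dv A$ and $|A|^2$ tend weakly to zero in $L^2$. It remains to identify the effect of $A_t+2\xi\cdot A$ in \eqref{boost}. We split the integral \eqref{Aint}.

\emph{Small heat times.} Put $s=\sigma/N^2$. By \eqref{lin} and the $L^4$ bound, $\psi(s)-e^{s\Delta}\psi\to0$ in $L^2$. By interpolation with \eqref{int}, so does its gradient divided by $N$. Hence, in $L^2_{loc}$,
$$g_n^{-1}\psi(s)\to e^{-\sigma}\Psi,\qquad N^{-1}g_n^{-1}\psi_s(s)\to ie^{-\sigma}\Psi_0 .$$
By \eqref{pt} and dominated convergence,
$$2\xi\cdot\big(A-A(s_-)\big)\rightharpoonup-\mu(1-e^{-2\Gamma^2})|\Psi|^2 .$$
For $A_t$ we use
$$\int_0^{s_-}|\psi_s|^2ds=\tfrac12(\rho_0-\rho_{s_-})+\dv\int_0^{s_-}\Re(\bar\psi_s\psi)\,ds .$$
The last integral is $O(s_-^{1/2})$ in $L^2$. The part of $A_t$ containing $w$ is $O(s_-)$ in $L^1$, by \eqref{Om}. Thus
$$A_t-A_t(s_-)\rightharpoonup\tfrac\mu2(1-e^{-2\Gamma^2})|\Psi|^2 .$$
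Both limits hold weakly in $L^2$.

\emph{The rest of $A_t$.} By \eqref{maj} and \eqref{aloc}, the local $L^2$ norm of $\psi_s(s)$ is $O(s^{-3/4}N^{-1/2})$. With \eqref{pt}, the local $L^1$ norm of $A_t(s_-)$ is $O(N^{-1/2}s_-^{-1/4})=O(\Gamma^{-1/2})$. This term is also bounded in $L^2$, so it disappears as $\Gamma\to\infty$.

\emph{The rest of $A$.} Test the equation with a function which is compactly supported in $t$ and Schwartz with compact spectrum in $x$. By \eqref{tube} and Lemma \ref{L4}, $A^{mid}$ contributes $O(\eta(\Gamma))$. The term $NP_{>N/100}(A(s_-)-A(s_+))$ is bounded in $L^2$ and tends weakly to zero. This leaves $2\xi\cdot A(s_+)$. Let
$$\vartheta_n(t)=\int_0^t2\xi\cdot A(1,t',2\xi t')\,dt' .$$
By \eqref{maj} and \eqref{aloc}, $\vartheta_n$ has bounded variation, so a subsequence converges pointwise to some $\vartheta$. Multiplying $\varphi$ by $e^{i\vartheta_n}$ subtracts $\vartheta_n'$ from the potential. By \eqref{int}, what remains is bounded by
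$$C_\Gamma\langle x\rangle^5\int_{s_+/2}^\infty N(\omega_s*\rho_s)(t,2\xi t)\frac{ds}s .$$
The time integral of the integrand is $O_\Gamma(s^{-1/2})$, by \eqref{maj} and \eqref{aloc}, and tends to zero by \eqref{iso}. So this term vanishes in the limit.

Letting $\Gamma\to\infty$, we see that $e^{i\vartheta}\Psi_0\in L^\infty_tL^2_x\cap L^4$ solves \eqref{NLS} in distributions. By Duhamel's formula it is continuous in $L^2$, and Dodson's theorem applies.
\end{proof}

The next lemma says that a fast packet meets the slow part of the energy only once.

\begin{lemma}\label{L6}
Let a narrow frame be a boost, let $J_n$ converge to a compact interval $J$, and let $s_0>0$. There is a measure $\varsigma$ on $J$, with $\varsigma(J)\le4\bar E+2$, such that
$$\limsup_nN\int_{J'_n}(\omega_s*\rho_s)\big(t,2\xi t+y_n(t)\big)\,dt\le C(\bar E)\,s^{-1/2}\varsigma(J')$$
whenever $s\ge s_0$, the intervals $J_n'\subset J_n$ converge to a closed interval $J'$, and the $y_n$ are affine functions with bounded coefficients.
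\end{lemma}

\begin{proof}
By \eqref{Om} there is $s_n\in[c(L)s_0,s_0]$ with $\int_{J_n}\Omega(s_n)\,dt\le1$. Let $f=|\psi(s_n)|$, extended constantly in $t$ outside $J_n$. We have $|\p_tf|\le|D\psi_t|$. By \eqref{int} and \eqref{pt}, $f$ and $\p_tf$ are bounded in $L^2(J_n\times\R^2)$. Therefore
\begin{equation}\label{slow}
\int\sup_tf^2dx\le C,\qquad\int\sup_{|t-t'|\le\epsilon}|f(t,x)-f(t',x)|^2dx\le C\epsilon,
\end{equation}
with $C$ independent of $n$.

Put $e=\xi/N$ and $t(x)=x\cdot e/2N$. Define a measure on $J_n$ by
$$\varsigma_n(J')=\int_{t(x)\in J'}f(t(x),x)^2dx=2N\int_{J'}\int_{x\cdot e=2Nt}f^2 .$$
Integrate the identity $\p_t\rho_s=2\dv\Re(\bar\psi_t\psi)-2\Re(\bar w\psi_s)$, at $s=s_n$, over $\{t\in J_n,\ x\cdot e>2Nt\}$. The $L^2$ norms of $\psi_t(s_n)$ on lines are bounded. We get
$$\varsigma_n(J_n)\le4\bar E+2+C\big(\varsigma_n(J_n)/N\big)^{1/2}.$$
Let $\varsigma$ be a weak limit of $\varsigma_n$.

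We have $\omega_s*\rho_s\lesssim\omega_s*f^2$, and $\omega_s(x)\le s^{-1/2}k(x\cdot e)$ with $\|k\|_{L^1(\R)}\lesssim1$. So it suffices to consider the surfaces $x\cdot e=2Nt+y_n(t)\cdot e+h$ and to average in $h$. Each of them is a graph $t=t(x)+o(1)$. By \eqref{slow}, $2N$ times the integral of $f^2$ over its part with $t\in J_n'$ has upper limit at most $\varsigma(J')$, and is bounded uniformly in $h$ and $n$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
For each window choose a frame $g_n^i$ by Lemma \ref{L3}. Along a subsequence any two of them are equivalent or orthogonal. This defines the classes. Each class has mass at least $c_0^2/2$. Each of its windows converges, in the coordinates of the class, to an interval of positive length on which $\iint|\Psi|^4\ge c_1(\bar E)$. Proposition \ref{P4}, applied to finitely many windows at a time, gives (a). It also shows that there are at most $k_0=4\bar E/c_0^2$ classes. In particular some class has positive upper density in $\mathbb N$.

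\emph{Such a class is broad.} Suppose that a narrow class contains at least $2dL$ of the indices $1,\dots,L$ for infinitely many $L$, where $d>0$. Fix an integer $\ell$. For such an $L$, cut the first $L$ windows into blocks of $\ell$ consecutive ones. At least $dL/\ell-1$ blocks contain $d\ell$ members of the class.

Work in the coordinates of one member. Choose a bounded time interval containing the times $|t|\le L$ of every member $i\le L$. Choose $s_0$ below the heat time $1/L$ of every such member. Apply Lemma \ref{L6} to the part of this interval covered by the first $L$ windows. The limits of the blocks just selected have positive length and disjoint interiors. Hence one of them has $\varsigma$ measure $O(\ell/dL)$.

The estimate of Lemma \ref{L6} is scale invariant, and equivalent frames move along paths $2\xi t+y_n(t)$. So for each member of this block, in its own coordinates and for $s\ge1/L$, the integral \eqref{iso} over the block with $T=L$ has upper limit $O(s^{-1/2}\ell/dL)$.

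Choose $n=n(L)$ so large that these bounds hold for $s=1,\frac12,\dots,\frac1L$, and that $|\xi|\ge L$ for each member. Letting $L\to\infty$, we obtain a new sequence of solutions on $\ell$ windows. At least $d\ell$ of these windows carry isolated frames satisfying Lemma \ref{L3}. (Condition \eqref{iso} for one value of $s$ implies it for all larger values.) By Proposition \ref{P4} these frames again fall into at most $k_0$ classes. One of the profiles thus has $\|\Psi\|_4^4\ge c_1d\ell/k_0$. For large $\ell$ this contradicts Lemma \ref{L5}.

\emph{The limit of a broad class.} Rescale so that its frame is the identity. A compact subinterval of the open limit interval is covered by finitely many windows, so $S$ is bounded there and $\psi_n\to\Psi$ in $L^2_{loc}$.

On $\{s>0\}$ all the fields are locally bounded with their $(s,x)$ derivatives. By \eqref{str}, $\psi$ and $A$ are also locally Lipschitz in $t$. So $\psi,\psi_s,A$ converge locally uniformly, $\psi_t,A_t$ converge weak-$*$, and \eqref{str} passes to the limit. So does \eqref{Aint}, whose integrand is $O(s^{-3/2})$ for $s\ge1$, and so does \eqref{heat}, by Fatou's lemma. In \eqref{max}, the range $\sigma\le\epsilon$ contributes $O(\epsilon^{1/2})$ in $L^{4/3}$, and the rest converges. Finally \eqref{lin} is preserved, and with \eqref{max} it shows that the limit attains $\Psi$ in $L^2$ at $s=0$.

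For the maps, choose isometries so that $d(u_n(0),Q)$ has bounded mean on the unit disc. In the case of $\Ht$, \eqref{SM} and Trudinger's inequality show that $y(t)=\int\chi\cosh d(u_n,Q)\,dx$ satisfies $|y'|\lesssim y$. Hence for either target $u_n$ is bounded in $W^{1,p}_{loc}$ for $p<2$, uniformly on bounded time intervals. By \eqref{SM}, $u_n$ converges in $C_{loc}(L^q_{loc})$, $q<\infty$, to a weak solution $U$. For almost every $t$ we have $\psi_n(t)\to\Psi(t)$ in $L^2_{loc}$. Also $A_n(0,t)$ converges weakly, because $\|A(0)-A(s)\|_1\lesssim s^{1/2}$. The orthonormal frames converge along a subsequence, so $\Psi(t)$ and $A(0,t)$ are the coordinates of $\nabla U(t)$ and of the connection. Thus $U$ is a caloric solution, and (b) holds.
\end{proof}

\section{Regularity results}\label{s:reg}

We first give a continuation criterion in the form we need; compare \cite{DS}.

\begin{lemma}\label{L7}
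Let $u$ be smooth on $I\ni0$, with $E(u)\le\bar E$ and $S_I(u)\le L$. Then $\sup_I\|D^k\psi(t)\|_2$ is bounded in terms of $L$ and the norms $\|D^j\psi(0)\|_2$, $j\le k$. If $I$ is maximal, then $u$ scatters.
\end{lemma}

\begin{proof}
By \eqref{str}, $(D_t-iD_jD_j)D^k\psi$ is a sum of terms $O(|D^a\psi||D^b\psi||D^c\psi|)$ with $a+b+c=k$. Apply Proposition \ref{P2} to $\phi=D^k\psi$ on an interval where $S$ is small. Then $\|H\|_{4/3}\lesssim S^{1/2}\|\phi\|_4$, up to terms bounded by induction on $k$. So \eqref{step} bounds $\phi$ in $L^\infty_tL^2_x\cap L^4$, and we iterate. Together with the conserved mass, these bounds control $u-Q$ in every $H^k$. Hence a maximal $I$ equals $\R$, and \eqref{var} gives the limits at $t=\pm\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If the bound fails, there are solutions with $S\to\infty$ and $BMO$ seminorms tending to zero. These seminorms are invariant under rescaling. So the limit in Theorem \ref{T1} is constant in $x$, although it has positive energy. The last claim follows from Lemma \ref{L7}.
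\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(a)]
Put $h=\cosh r$, $m=h-1$, $X=\sinh r\,\nabla\theta$, and
$$p=\tanh(r/2)X,\qquad Y=(h+1)p,\qquad\Phi=\log\frac{1+h}2,\qquad\mathcal H=\frac{|\nabla r|^2+h|X|^2}{1+h}.$$
In polar coordinates \eqref{SM} reads $\p_tm=-\dv Y$ and $\sinh r\,\p_t\theta=\Delta r-h\sinh r|\nabla\theta|^2$. This gives
\begin{equation}\label{cons}
\p_tm+\dv Y=0,\qquad\p_tp_j+\p_k\Sigma_{jk}=\p_j\Delta\Phi,
\end{equation}
where $\Sigma_{jk}=\langle\p_ju,\p_ku\rangle+(\mathcal H-\frac12|\nabla u|^2)\delta_{jk}$ has trace $2\mathcal H$. Since $\tanh^2(r/2)\le m/2$, every set $B\subset\R^2$ satisfies
\begin{equation}\label{CS}
\Big|\int_Bp\Big|^2\le\frac{\mathcal M}2\int_B|X|^2 .
\end{equation}
So \eqref{G} implies $\int|\nabla r|^2\le2\varepsilon_0$ at all times.

Suppose that there is no uniform bound for solutions satisfying \eqref{G} with $E\le\bar E$. Scale so that $\mathcal M(u_n)=1$, and let $U$ be given by Theorem \ref{T1}. By the last remark of Section \ref{s:form} and Lemma \ref{L3} with $\bar E=1$, $E(U)$ exceeds a universal constant. Take $\varepsilon_0$ below this constant.

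\emph{The scale of $U$ is fixed.} Suppose that rescalings of maps $u_n(t_n)$, with scales $\lambda_n$, converge in $L^2_{loc}$ to a map of energy $E(U)$. If $\lambda_n\to\infty$, the rescaled masses tend to zero and the limit is constant. If $\lambda_n\to0$, a disc of radius $\lambda_n^{1/2}$ carries energy at least $E(U)-o(1)$ and momentum $o(1)$. Then \eqref{CS} on its complement gives $E-|\mathcal P|^2\ge E(U)-o(1)$, contrary to \eqref{G}. So $\lambda_n\sim1$, and the isometries are bounded because the mass is.

Apply this to $U$ and, by a diagonal argument, to the limit points of its orbit. We conclude that $U$ may be taken with bounded mass, with $\int|\nabla r|^2\le2\varepsilon_0$, and with the maps $U(t,x(t)+\cdot)$ precompact. It satisfies \eqref{cons}, being a limit of smooth solutions. The $L^1_x$ norms of $m$, $m^2$, $\Phi$, $p$, $Y$ and $\Sigma$ are bounded, by Trudinger's inequality.

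\emph{Two inequalities.} Let $F=m^2(h-9)/h$. Completing the square in $X$ gives, for every $v\in\R^2$,
\begin{equation}\label{sq}
2\mathcal H-v\cdot p-\tfrac12v\cdot Y+\tfrac12|v|^2m\ \ge\ \frac{2|\nabla r|^2}{1+h}-\frac{|v|^2}{32}F .
\end{equation}
Moreover $\int F\le0$ if $\varepsilon_0$ is small. Indeed, $F\le0$ for $r\le2$ and $F\le-1$ for $1\le r\le2$. Trudinger's inequality for $(r-1)_+$ gives $\int_{r>2}e^{2r}\le Ce^{-c/\varepsilon_0}|\{r>1\}|$, with universal constants.

\emph{The virial argument.} We use a localized interaction functional, as in \cite{DM}. Let $\eta>0$, let $B=B(x(t),R_0)$, and write $m_B,p_B,Y_B$ for integrals over $B$. The limit points of the orbit are nonconstant and have $r\in H^1$. So there is $c>0$ such that, for all $t$ and all large $R_0$,
$$m_B\ge c,\qquad\int_B\frac{2|\nabla r|^2}{1+h}\ge c .$$
The energy outside $B$ is uniformly small for large $R_0$. By Cauchy--Schwarz and the Gagliardo--Nirenberg and Trudinger inequalities, we can fix $R_0$ so that $\int_{B^c}(|p|+|Y|+m^2)\le\eta$. Then $\int_BF\le8\eta$.

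Choose a compactly supported radial $\chi\ge0$, equal to $1$ for $|z|\le2R_0$, which decreases so slowly that $|z||\nabla\chi|+|\nabla^3(z\chi)|\le\eta$. The function
$$\mathcal I(t)=\iint\chi(x-y)\,(x-y)\cdot p(t,x)\,m(t,y)\,dx\,dy$$
is bounded on $\R$. By \eqref{cons},
\begin{align*}
\mathcal I'&=\iint\chi(x-y)\big(2\mathcal H(x)m(y)-p(x)\cdot Y(y)\big)\,dx\,dy+O(\eta)\\
&\ge m_B\int_B2\mathcal H-p_B\cdot Y_B-C\eta .
\end{align*}
With the bounded vector $v=Y_B/m_B$, the main term is $m_B$ times the integral over $B$ of the left side of \eqref{sq}. Hence $\mathcal I'\ge c^2-C\eta$ on all of $\R$. For small $\eta$ this is a contradiction. So the uniform bound holds, and Lemma \ref{L7} gives scattering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
Assume $f\ne0$. Rescale the data to $\exp_Q(\epsilon e^{ix\cdot e}f(\epsilon x))$, with $|e|=1$ and $\epsilon=1/|\xi|$. For $\St$, define $\mathcal M$ and $\mathcal P$ with $m=1-\cos r$. They are conserved as long as $r<\pi$. As $\epsilon\to0$, the quantities $E$, $\mathcal M$ and $|\mathcal P|$ all tend to $\frac12\|f\|_2^2$. Hence $E-|\mathcal P|^2/\mathcal M\to0$, and (a) settles the case of $\Ht$.

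For $\St$ choose $\frac12\|f\|_2^2<\bar E<E_*$ and a small $\delta$. Let $I\ni0$ be an interval on which $r\le\delta$. By Theorem \ref{T2} and Lemma \ref{L7}, $\|D\psi(t)\|_2$ is bounded on $I$, uniformly in $\epsilon$. Hence so is $\|\nabla r(t)\|_4$.

We have $\tan^2(r/2)\le m/2+(1+C\delta^2)r^4/16$. Combine Cauchy--Schwarz with Weinstein's inequality \cite{We}, $\|r\|_4^4\le2E_*^{-1}\|r\|_2^2\|\nabla r\|_2^2$. This gives
$$E-\frac{|\mathcal P|^2}{\mathcal M}\ \ge\ \frac12\Big(1-(1+C\delta^2)\frac{\bar E}{E_*}\Big)\|\nabla r(t)\|_2^2 .$$
So $\|\nabla r(t)\|_2\to0$ uniformly on $I$, and then $\|r(t)\|_\infty^2\lesssim\|r(t)\|_4\|\nabla r(t)\|_4\to0$. By continuity, for small $\epsilon$ the bound $r\le\delta$ holds on the whole maximal interval. Theorem \ref{T2} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout, A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. AMS 359 (2007).
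\bibitem{BIKT1} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).
\bibitem{BIKT2} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. 162 (2013).
\bibitem{BIKT3} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions: the $\Ht$ target}, Kyoto J. Math. 56 (2016).
\bibitem{CSU} N.-H. Chang, J. Shatah, K. Uhlenbeck, \emph{Schr\"odinger maps}, CPAM 53 (2000).
\bibitem{CH1} P.-H. Chung, D. Han, \emph{Large-data global criteria for two-dimensional critical-energy Schr\"odinger maps}, arXiv:2610.02721.
\bibitem{CH2} P.-H. Chung, D. Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.
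\bibitem{DW} W. Ding, Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001).
\bibitem{DL} R. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016).
\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015).
\bibitem{D3} B. Dodson, \emph{Bilinear Strichartz estimates for the Schr\"odinger map problem}, arXiv:1210.5255.
\bibitem{DM} B. Dodson, J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, Math. Res. Lett. 25 (2018).
\bibitem{DS} B. Dodson, P. Smith, \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. AMS 367 (2015).
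\bibitem{IT} M. Ifrim, D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.
\bibitem{KM} C. Kenig, F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).
\bibitem{KSV} R. Killip, B. Stovall, M. Visan, \emph{Scattering for the cubic Klein--Gordon equation in two space dimensions}, Trans. AMS 364 (2012).
\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, CPAM 58 (2005).
\bibitem{KS} J. Krieger, W. Schlag, \emph{Concentration compactness for critical wave maps}, EMS, 2012.
\bibitem{Li} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: energy critical case}, JEMS 25 (2023).
\bibitem{McG} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. PDE 32 (2007).
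\bibitem{MRR} F. Merle, P. Rapha\"el, I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).
\bibitem{MV} F. Merle, L. Vega, \emph{Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D}, IMRN (1998).
\bibitem{NSU} A. Nahmod, A. Stefanov, K. Uhlenbeck, \emph{On Schr\"odinger maps}, CPAM 56 (2003); erratum, 57 (2004).
\bibitem{Pe} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, CMP 330 (2014).
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. ENS 42 (2009).
\bibitem{Sm1} P. Smith, \emph{Geometric renormalization below the ground state}, IMRN (2012).
\bibitem{Sm2} P. Smith, \emph{Conditional global regularity of Schr\"odinger maps: subthreshold dispersed energy}, Anal. PDE 6 (2013); and arXiv:1112.0251.
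\bibitem{Ste} E. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton, 1970.
\bibitem{ST} J. Sterbenz, D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, and \emph{Regularity of wave-maps in dimension $2+1$}, CMP 298 (2010).
\bibitem{Str} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps III--VII}, preprints, 2008--2009; for the caloric gauge see Part IV.
\bibitem{Ta} D. Tataru, \emph{Schr\"odinger maps}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (2012).
\bibitem{Wei} X. Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.
\bibitem{We} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, CMP 87 (1983).
\end{thebibliography}

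\end{document}
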